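\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\tE}{\widetilde{\mathbb{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
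\newcommand{\law}{\stackrel{\mathrm{law}}{=}}

\begin{document}

\title[The Derrida--Lebowitz function for smooth noise]{The Derrida--Lebowitz function for the directed polymer on a long cylinder with smooth noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Brownian directed polymer on a torus of length $L$ with a fixed cross-section of any dimension. The environment is Gaussian and white in time, and its spatial covariance is any smooth, non-negative function with compact support. We send $L\to\infty$ at fixed inverse temperature $\beta$, and only afterwards let $\beta\to0$. In this limit we prove that the long time cumulant generating function of the free energy converges, in the KPZ scaling, to the explicit function of Derrida and Lebowitz. In particular, for every fixed small $\beta$ the finite size correction to the free energy is of exact order $1/L$, as predicted by Krug and Meakin. The proof uses neither replicas nor a formula for the invariant measure.
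\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}

Fix $d\geq1$ and $W>0$, and let $\M=\T_W^{d-1}$, which is a point when $d=1$. We consider the directed polymer described by the It\^o stochastic heat equation
\begin{equation}\label{e.she}
\partial_tZ=\frac12\Delta Z+\beta ZV(t,z),\qquad t>0,\quad z=(x,m)\in\T_L\times\M .
\end{equation}
The potential $V$ is centered Gaussian, with
\[
\E[V(t,z)V(s,z')]=\delta(t-s)R(z-z').
\]
Here $R$ is the periodization of a fixed function in $C_0^\infty(\R^d)$ which is non-negative, positive definite and has integral one. Let $Z_t$ be the total mass of the solution started from a point mass, and put
\begin{equation}\label{e.def}
\gamma_L=\lim_{t\to\infty}\frac1t\E\log Z_t,\qquad \lambda_L(\theta)=\lim_{t\to\infty}\frac1t\log\E Z_t^{\theta},\quad \theta\in\R .
\end{equation}
Both limits exist by sub- and supermultiplicativity. We write $\gamma_\infty$ for the free energy on the infinite cylinder $\R\times\M$. The effective noise strength and the KPZ units of height and time are
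\begin{equation}\label{e.units}
\chi=\frac{\beta^2}{W^{d-1}},\qquad \sigma=(\chi L)^{1/2},\qquad \tau=\chi^{-1/2}L^{3/2}.
\end{equation}
Let $\Li_s$ be the polylogarithm, that is, the continuation of $\sum_{k\geq1}\zeta^k/k^s$ to $\zeta<1$.

\begin{theorem}\label{t.main}
For every $d$, $W$ and $R$ as above, and every $n\in\R$,
\begin{equation}\label{e.main}
\lim_{\beta\to0}\limsup_{L\to\infty}\Big|\tau\Big[\lambda_L\Big(\frac n\sigma\Big)-\gamma_\infty\frac n\sigma\Big]-G(n)\Big|=0 .
\end{equation}
The function $G$ is real analytic on $\R$, and it is determined by
\begin{equation}\label{e.DL}
G(n)=-\frac{\Li_{5/2}(\zeta)}{2\sqrt{2\pi}}\qquad\text{when}\qquad n=\frac{\Li_{3/2}(\zeta)}{\sqrt{2\pi}},\quad \zeta<1 .
\end{equation}
Moreover,
\begin{equation}\label{e.KM}
\lim_{\beta\to0}\limsup_{L\to\infty}\Big|\frac{2L}{\chi}(\gamma_\infty-\gamma_L)-1\Big|=0 .
\end{equation}
\end{theorem}

Near the origin, $G(n)=-\frac12n+\frac{\sqrt\pi}8n^2+O(n^3)$. By \eqref{e.KM}, for each fixed small $\beta$ and all large $L$, the difference $\gamma_\infty-\gamma_L$ lies between two positive multiples of $1/L$. For such $\beta$ we also show that the free energy on the infinite cylinder has fluctuations $O(t^{1/3})$, see Proposition~\ref{p.kernel}.

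\subsection{Context}

Derrida and Lebowitz \cite{DL} obtained the function \eqref{e.DL} from the Bethe ansatz for the totally asymmetric exclusion process on a ring. Derrida and Appert \cite{DA} conjectured that it is common to all models in the $1+1$ KPZ class. Its linear term is the $1/L$ correction to the growth rate predicted by Krug and Meakin \cite{KM}. Brunet and Derrida \cite{BD} recovered it by the replica method for \eqref{e.she} with spacetime white noise, and they asked what happens for more general correlations.

Brunet, Gu and Komorowski \cite{BGK} took up that question. They proved the formula $\gamma_L=-\frac{\beta^2}{2L}-\frac{\beta^4}{24}$ for white noise. For smooth noise they expanded $\gamma_L$ in $\beta$ at fixed $L$, and then let $L\to\infty$ in the coefficients. With that order of limits the polymer stays close to Brownian motion. If $L$ is of order $\beta^{-2}$, one is in the intermediate disorder regime \cite{AKQ}, where the model converges to the white noise equation. Theorem~\ref{t.main} concerns the opposite order of limits. There the polymer is localized, $L$ is arbitrarily large compared with every scale set by $\beta$, and errors must be controlled uniformly in time.

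The published results at this scale that we know of rely on exact formulas or on an explicit invariant measure. For white noise we refer to \cite{DGK} and the survey \cite{GKs}. For exclusion processes and exponential last passage percolation we refer to \cite{BLL,ACS}. With smooth noise the invariant measure is not known, and for $d\geq2$ the paths are not even ordered. The diffusive behavior of the height profile in general growth models is described as an open problem in \cite{GKp}.

The proof has two parts. The first starts from the integration by parts of Gu and Quastel \cite{GQ}, who used the exchangeability of two polymers after they meet to show that the white noise equation preserves Brownian motion; see also \cite{RSZZ}. For smooth noise their cancellation is not exact. We bound the error made in each short time interval by the amount of the two polymer measures that gets coupled in that interval. These amounts sum to at most a constant, so the total error is small uniformly in time. As a result, every scaling limit is a local max-plus kernel which preserves the Brownian bridge.

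In the second part we compute the large deviations of any such kernel. Locality and invariance determine the law of the height along staircases which switch between two nearby times. The cubic term that appears is the one in the identity of Rains \cite{Ra} and Emrah, Janjigian and Sepp\"al\"ainen \cite{EJS}. We deduce a form of the skew time reversibility known for the KPZ fixed point \cite{MQR}. It implies that the principal eigenfunction of the dynamics is that of the transfer operator of non-intersecting Brownian bridges, which plays the role of Baxter's $Q$-operator. The polylogarithms then come from the pressure of a free Fermi gas.

Section~\ref{s.ibp} contains the integration by parts, and Section~\ref{s.limit} the construction of the scaling limits. In Section~\ref{s.short} we study their short time behavior. Theorem~\ref{t.main} is proved in Section~\ref{s.proof}, and Section~\ref{s.remarks} lists what remains open.

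\section{An integration by parts with a uniform error}\label{s.ibp}

From now on $\beta$ is small and $L$ is large. Constants $C,c$ do not depend on $\beta$, $L$ or $t$, while $C_\beta$, $c_\beta$ and $t_0=t_0(\beta)$ may depend on $\beta$.

We lift the paths to $\R\times\M$, so that the potential is $L$-periodic in $x$, and we allow $L=\infty$. For a path $X$ and a time interval $I$, let
\[
\cE_I(X)=\exp\Big\{\beta\int_IV(s,X_s)ds-\frac12\beta^2R(0)|I|\Big\}.
\]
The Green function on $\R\times\M$ is $p_t(z,z')e^{\hat H_t(z,z')}$, where $p_t$ is the heat kernel and $e^{\hat H_t}$ is the average of $\cE_{[0,t]}$ over the Brownian bridge. For a deterministic path $b$, the field $V^b(s,z)=V(s,z+b(s))$ has the same law as $V$. Taking $b$ affine shows that $\hat H_t$ is stationary under separate translations of $x$ and $x'$. We call this shear invariance.

Let $H_1,\dots,H_k$ be the logarithms of the partition functions on $[0,t]$ started from points $z_1,\dots,z_k$, with a common terminal condition. This condition is either a point mass or, when $L<\infty$, the function $e^{B(x)}$. Here $B$ is an independent Brownian bridge on $\T_L$ with diffusivity $\chi$ and zero spatial mean. Its covariance $\Gamma$ satisfies
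\begin{equation}\label{e.Gamma}
\Gamma'(x)=\chi\big(x/L-S(x)\big),\qquad S(x)=\lfloor x/L\rfloor+\tfrac12 .
\end{equation}
Let $\Phi=\exp\sum_i\lambda_iH_i$. Under $\tE$, the environment has density $\Phi/\E\Phi$, and given the environment, $X^1,\dots,X^k$ are independent samples of the corresponding polymer measures.

We use two standard Gaussian facts. First, suppose that $H_j$ is computed from $V^{\eta b}$ and $B(\cdot+\eta b_1(t))$, and the other $H_i$ from $V$ and $B$. Only cross-covariances depend on $\eta$, so Gaussian interpolation gives
\begin{equation}\label{e.ibp}
\frac{d}{d\eta}\Big|_{\eta=0}\log\E\Phi=\lambda_j\sum_{i\neq j}\lambda_i\,\tE\Big[\beta^2\int_0^tb(s)\cdot\nabla R(X^j_s-X^i_s)ds+b_1(t)\Gamma'(X^j_t-X^i_t)\Big].
\end{equation}
The last term is absent for a point mass. Second, let $\E_I$ integrate over the noise in $I$. Multiplying by $\cE_I(X)^{\pm1}$ shifts $V$ by $\pm\beta R(\cdot-X_s)$, and this changes each $H_i$ by at most $\beta^2R(0)|I|$. Hence, for any two fixed paths,
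\begin{equation}\label{e.plant}
\E_I\big[\Phi\,\cE_I(X)^{\pm1}\cE_I(X')^{\pm1}\big]=\exp\Big\{O\Big(\beta^2|I|\big(1+\textstyle\sum_i|\lambda_i|\big)\Big)\Big\}\,\E_I\Phi .
\end{equation}

\begin{lemma}\label{l.ibp}
Let $\sum|\lambda_i|\leq2$ and $t\geq t_0$. Let $X,X'$ be two of the paths, and let $D$ be the first coordinate of $X'-X$.

(a) If $L=\infty$ and the terminal condition is a point mass, then
\[
\Big|\tE\,\beta^2\int_0^t\Big(1-\frac st\Big)\partial_1R(X'_s-X_s)ds\Big|\leq C\chi+C_\beta\1\{|D_0|\leq C_\beta\sqrt t\}.
\]

(b) If $L\leq t\leq L^{7/4}$ and the terminal condition is $e^B$, then
\[
\Big|\tE\Big[\beta^2\int_0^t\partial_1R(X'_s-X_s)ds-\chi\big(S(D_t)-S(D_0)\big)\Big]\Big|\leq C\beta^{2/5}\chi+C_\beta\1\{\dist(D_0,L\Z)\leq C_\beta\sqrt t\}.
\]
\end{lemma}

\begin{proof}
Cut $[0,t]$ into intervals of equal length $K\in[\beta^{-4/5},2\beta^{-4/5}]$. In both cases the functional is a sum of terms $\cF_I$, one for each interval, and $\cF_I$ changes sign when $X$ and $X'$ are exchanged. Put $\kappa=1$ in (a) and $\kappa=\beta^{2/5}$ in (b). Both $K^{-1/2}$ and $\beta^2K^2$ are $O(\beta^{2/5})$.

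\emph{Step 1: no noise.} Take the time interval $[0,3K]$, with $I=[K,2K]$. Let $g$ be a positive measure on $\T_L\times\M$, and let $p$ be the heat kernel of that space at time $3K$. Let $\mathbf E^g_{a,a'}$ denote the integral over two Brownian paths from $a,a'$ whose endpoints $c,c'$ are weighted by $g(dc)g(dc')$. Set
\[
\cM(a,a')=\iint\min\{p(a,c)p(a',c'),\,p(a,c')p(a',c)\}\,g(dc)g(dc').
\]
We claim that
\begin{equation}\label{e.free}
|\mathbf E^g_{a,a'}\cF_I|\leq C\kappa\chi\,\cM(a,a'),\qquad \mathbf E^g_{a,a'}|\cF_I|\leq CK\chi\,\cM(a,a').
\end{equation}

Suppose first that $d=1$ and $L=\infty$, with $S=\frac12\operatorname{sgn}$. Measure time in units of $K$ and space in units of $\sqrt K$. Then $R$ becomes a probability density $r_K$ supported within $O(K^{-1/2})$ of the origin. The difference $D$ has the kernel $q_s(x)=(4\pi s)^{-1/2}e^{-x^2/4s}$ and is independent of the center of mass. Put $U_s(x)=q_s(x-D_0)$ and $U^*_s(x)=q_{3-s}(D_3-x)$. The heat equation gives
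\[
\frac d{ds}\int SU_sU^*_s\,dx=-\big(U^*_s\partial_xU_s-U_s\partial_xU^*_s\big)(0).
\]
So in case (b) the conditional mean of $\cF_I/\chi$ given $D_3$, multiplied by the density of $D_3$, equals
\[
\int_1^2\Big[-2(U_s\partial_xU^*_s)(0)+\partial_x(U_sU^*_s)(0)-\int r_K\,\partial_x(U_sU^*_s)\,dx\Big]ds .
\]
The first term is odd in $D_3$, so it vanishes against the symmetric weight $g\otimes g$. The rest is $O(K^{-1/2})e^{-(D_0^2+D_3^2)/9}$. In case (a) only the last term is present, with a bounded factor, and it is $O(1)e^{-(D_0^2+D_3^2)/9}$. For $|\cF_I|/\chi$ we get $O(K)e^{-(D_0^2+D_3^2)/9}$, because $\cF_I=0$ unless $D$ comes within $O(K^{-1/2})$ of the origin during $I$.

Let $\bar a=(a+a')/2$, $\tilde g(dc)=e^{-(c-\bar a)^2/6}g(dc)$, and $\Sigma=\sum_{j\in\Z}\tilde g([j,j+1))^2$. The density of the center of mass times $g\otimes g$ is a constant multiple of $e^{D_3^2/12}\tilde g\otimes\tilde g$. The quantities in \eqref{e.free} are therefore bounded by $C\kappa\chi$, respectively $CK\chi$, times
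\[
e^{-D_0^2/9}\iint e^{-D_3^2/36}\,\tilde g(dc)\tilde g(dc')\leq Ce^{-D_0^2/9}\,\Sigma .
\]
The part of $\cM$ with $|D_3|\leq1$ is at least $ce^{-(|D_0|+1)^2/12}\Sigma$. This proves \eqref{e.free} in the present case.

For $d\geq2$, the components in $\M$ are independent of the first coordinates. Their densities at the final time, and at times in $I$ given the endpoints, are uniform up to a factor $1+O(e^{-cK})$. We may thus average $R$ and $g$ over $\M$, with an error $O(Ke^{-cK})\chi\cM$. The average of $\beta^2R$ has integral $\chi$, so we are back in one dimension. For $L<\infty$, $\cF_I$ is the sum of the functionals just treated over the lifts $a'+jL$, $j\in\Z$. A sum of minima is at most the minimum of the sums, so the corresponding parts with $|D_3|\leq1$ add up to at most $\cM$. This proves \eqref{e.free}.

\emph{Step 2: interior intervals.} Let $\mu_s,\mu'_s$ be the forward solutions on $\T_L\times\M$ for the two polymers, $g_s$ their common backward solution, and $Z,Z'$ their partition functions. Put
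\[
\omega_s=\tfrac12(\mu_s\otimes\mu'_s-\mu'_s\otimes\mu_s),\qquad A_s=\frac1{ZZ'}\iint|\omega_s|\,g_s\otimes g_s\in[0,1].
\]
Let $I^+=[s_-,s_+]$ be the union of $I$ and its two neighbors, and write $\omega=\omega_{s_-}$, $g=g_{s_+}$. Let $Z(a,c)$ be the Green function of $\T_L\times\M$ over $I^+$. Since $\omega$ is antisymmetric,
\[
\omega_{s_+}(c,c')=\frac12\iint\omega(da,da')\big[Z(a,c)Z(a',c')-Z(a,c')Z(a',c)\big].
\]
From $\frac12|x-y|=\frac12(x+y)-\min(x,y)$ we obtain
\begin{equation}\label{e.diss}
A_{s_-}-A_{s_+}\geq\frac1{ZZ'}\iint|\omega|\iint\min\{Z(a,c)Z(a',c'),Z(a,c')Z(a',c)\}\,g\otimes g .
\end{equation}
The same computation shows that $A_s$ is non-increasing.

The weight $\Psi=\Phi/(ZZ')$ has the same form as $\Phi$. Put $J=\E_{I^+}\Psi$. In the polymer average $\langle\cF_I\rangle$ we may replace $\mu_{s_-}\otimes\mu'_{s_-}$ by $\omega$, by antisymmetry. Then \eqref{e.plant} and \eqref{e.free} give
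\begin{equation}\label{e.upper}
\big|\E_{I^+}[\Phi\langle\cF_I\rangle]\big|=J\Big|\iint\omega\,\mathbf E^g_{a,a'}\big[\cF_I(1+O(\beta^2K))\big]\Big|\leq C\kappa\chi J\iint|\omega|\,\cM .
\end{equation}
Let $\xi$ be the minimum in \eqref{e.diss} with each Green function divided by the heat kernel. Jensen's inequality and \eqref{e.plant}, with negative exponents, give $\E_{I^+}[\Psi/\xi]\leq CJ$. By the Cauchy--Schwarz inequality, $\E_{I^+}[\Psi\xi]\geq cJ$. Hence the right side of \eqref{e.upper} is at most $C\kappa\chi\,\E_{I^+}[\Phi(A_{s_-}-A_{s_+})]$. The intervals $I^+$ overlap at most three times, so the interior intervals contribute $O(\kappa\chi)$ in total.

\emph{Step 3: the last interval.} In (a) it contributes $O(C_\beta/t)$. In (b), condition on the noise before time $t-2K$, and integrate over the later noise and over $B$. A pair of paths which are at $a,a'$ at that time receives a weight $J(X,X')$. Since $\Gamma$ is $\chi$-Lipschitz, the argument for \eqref{e.plant} shows that $\log J(X,X')$ differs from its value on the constant paths by
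\[
O\big(\beta^2K+\chi|X_t-a|+\chi|X'_t-a'|\big).
\]
Now apply \eqref{e.free} with $g$ the Lebesgue measure, for which $\cM\leq1$. The conditional mean of $\cF_I$ given $a,a'$ is $O(\kappa\chi)$.

\emph{Step 4: the first interval.} Apply \eqref{e.plant} to all of $[0,t]$, and in (b) also to $B$, for which $|\Gamma|\leq\chi L\leq t$. The law of the two paths under $\tE$ then has density at most $e^{Ct}$ with respect to their law without noise. So during the first interval $D$ moves by at most $C_\beta\sqrt t$, apart from a drift $O(|D_0|K/t)$ in (a), with Gaussian tails beyond that distance. It follows that $|\tE\cF_I|\leq C_\beta$, and that $|\tE\cF_I|\leq C_\beta e^{-t}$ when the indicator in the statement vanishes.
\end{proof}

\begin{proposition}\label{p.incr}
Let $t\geq t_0$, let $q,q'$ be two pairs of endpoints, and let $\Delta=\hat H_t(q)-\hat H_t(q')$.

(a) If $L=\infty$, the first coordinates of $q$ and $q'$ differ by at most $\eta$, and $|\lambda|\leq\frac14$, then
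\begin{equation}\label{e.incr}
\log\E e^{\lambda\Delta}\leq\lambda^2(C\chi\eta+C_\beta\sqrt t)+C|\lambda| .
\end{equation}
For any $L$ and $\lambda$,
\begin{equation}\label{e.micro}
\log\E e^{\lambda\Delta}\leq Ct|q-q'|(|\lambda|+\lambda^2).
\end{equation}

(b) Take the terminal condition $e^B$ and $L\leq t\leq L^{7/4}$. If $z_i=(x_i,0)$ with $x_i\in[0,L]$, $\sum\lambda_i=0$ and $\sum|\lambda_i|\leq2$, then
\[
\Big|\log\E\Phi-\frac12\sum_{i,j}\lambda_i\lambda_j\Gamma(x_i-x_j)\Big|\leq\Big(\sum_i|\lambda_i|\Big)^2\big(C\beta^{2/5}\chi L+C_\beta\sqrt t\big).
\]
\end{proposition}

\begin{proof}
(a) By H\"older's inequality and time reversal, it is enough to move the starting point, either in $x$ or in $m$. Moving $x$ amounts to the shift $b(s)=(1-s/t)e_1$. Integrating \eqref{e.ibp} and using Lemma~\ref{l.ibp}(a) gives \eqref{e.incr}, and the trivial bound on $\nabla R$ gives \eqref{e.micro}.

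To move $m$ in a direction $e$, use $b(s)=(1-s)_+e$. The right side of \eqref{e.ibp} is $O(\lambda^2)$, and Girsanov's formula adds $\lambda\tE[e\cdot(X_1-X_0)]$, where the displacement is lifted from $\M$. Without noise this displacement has Gaussian tails, uniformly in the position $X_1$. By \eqref{e.plant} on $[0,1]$, the added term is $O(|\lambda|+\lambda^2)$. Both bounds follow.

(b) Apply \eqref{e.ibp} with $b\equiv e_1$, which moves $x_j$. By Lemma~\ref{l.ibp}(b) and \eqref{e.Gamma}, the expectation there equals $\Gamma'(x_j-x_i)+\frac\chi L\tE[\Delta_j-\Delta_i]$, up to the error in the lemma. Here $\Delta_i$ is the displacement of the first coordinate of $X^i$. We have $\sum_{i\neq j}\lambda_i(\Delta_j-\Delta_i)=-\sum_i\lambda_i\Delta_i$, and this has mean zero. Indeed, by shear invariance and the stationarity of $B$, inserting $e^{\theta\Delta_i}$ in every partition function adds $\theta^2t/2$ to every $H_i$ in law. This leaves $\E\Phi$ unchanged, and we differentiate at $\theta=0$. It remains to integrate in the $x_j$, starting from $x_1=\dots=x_k=0$, where $\Phi=1$.
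\end{proof}

\section{Scaling limits of the Green function}\label{s.limit}

Put $\sigma_t=(\chi^2t)^{1/3}$ and $\ell_t=(\chi t^2)^{1/3}$. Then $\sigma_t^2=\chi\ell_t$, $\ell_t^2/t=\sigma_t$, $\sigma_\tau=\sigma$ and $\ell_\tau=L$. Let $Q_\rho$ be the set of pairs of endpoints with $|x|,|x'|\leq\rho\ell_t$. By shear invariance, the next result applies to every translate of $Q_1$.

\begin{proposition}\label{p.kernel}
Let $t\geq t_0$, $L\leq\infty$ and $y>0$.

(a) $\Pb[\sup_{Q_1}\hat H_t>\gamma_\infty t+y\sigma_t]\leq Ce^{-cy}$.

(b) $\Pb[\inf_{Q_1}\hat H_t<\gamma_\infty t-y\sigma_t]\leq Ce^{-cy}+Ce^{-c(L/\ell_t)^2}$.

(c) Let $F\subset Q_1$ have at most $t^{10d}$ points, and let $\rho\leq L/(4\ell_t)$. With probability at least $1-Ce^{-c\rho^2}$, for all endpoints in $F$ the paths which stay in $\{|x|\leq\rho\ell_t\}$ carry at least half of the partition function.
\end{proposition}

\begin{proof}
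We may assume that $y$ and $\rho$ are large. By \eqref{e.micro} and chaining, replacing $Q_1$ by a $t^{-2}$-net changes the supremum and the infimum by a variable with a uniform exponential tail. Such a net has fewer than $t^{10d}$ points. In Steps 1--3 we take $L=\infty$.

\emph{Step 1: oscillation.} We claim that
\begin{equation}\label{e.osc}
\E\exp\{\osc_{Q_\rho}\hat H_t/\sigma_t\}\leq e^{C\rho},\qquad\rho\geq1 .
\end{equation}
By \eqref{e.incr}, the increments at a dyadic scale $\eta\in[t^{-2},\ell_t]$ have size $(\chi\eta)^{1/2}+C_\beta t^{1/4}$. There are $O(\log t)$ such scales, and $t^{1/4}\log^2t\ll\sigma_t$. Chaining therefore bounds $\E\exp\{4\osc_{Q_1}\hat H_t/\sigma_t\}$ by a constant. Cover $Q_\rho$ by $O(\rho^2)$ translates of $Q_1$, and compare their centers with the origin by \eqref{e.incr}, with $\lambda=\pm4/\sigma_t$. This gives \eqref{e.osc}.

\emph{Step 2: localization.} Let $r_j=2^{-j}t$ and $u_j=2^{-j/2}\rho\ell_t/10$, until $r_j$ is of order $t^{1/10}$. Then $\rho_j=u_j/\ell_{r_j}=2^{j/6}\rho/10$ and $u_j^2/r_j=\rho^2\sigma_t/100$. Consider the following event. For every $j$, every dyadic time interval of length $r_{j+1}$, every $i\geq1$ and every box of radius $3iu_j$ centered on a $u_j$-grid in $Q_\rho$, the oscillation of the corresponding $\hat H$ is at most $i^2u_j^2/(4r_j)$. By \eqref{e.osc}, it fails with probability at most
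\[
\sum_{i,j}C4^j\exp\{Ci\rho_j-ci^2\rho_j^2\}\leq Ce^{-c\rho^2}.
\]
Given the endpoints of a dyadic interval of length $r_j$, the law of the polymer's midpoint is the free law reweighted by two factors $e^{\hat H}$. On our event, a deviation from the chord between $iu_j$ and $(i+1)u_j$ thus has conditional probability at most $Ce^{-i^2u_j^2/r_j}$. Note that $\sum u_j<0.4\rho\ell_t$.

Without noise, a deviation $\rho\ell_t/2$ inside one of the shortest intervals has probability at most $\exp\{-c_\beta\rho^2t^{6/5}\}$. Since $\E\cE=1$ and $\E e^{-\hat H_t}\leq e^{Ct}$, Markov's inequality handles these paths at all points of $F$. In conclusion, with probability at least $1-Ce^{-c\rho^2}$, for all endpoints in $F$ the polymer leaves $\{|x|\leq\rho\ell_t\}$ with probability at most $e^{-c\rho^2\sigma_t}$.

\emph{Step 3: one point.} Let $\xi=\hat H_t(0,0)$, and let $\xi'$ be its translate by $3\rho\ell_t$. Outside an event of probability $Ce^{-c\rho^2}$, they are within $\log2$ of two independent variables, by Step 2. Also $\Pb[|\xi-\xi'|>y\sigma_t]\leq e^{C\rho-y}$ by \eqref{e.osc}. The choice $\rho=\sqrt y$ shows that $\xi$ has an exponential tail on the scale $\sigma_t$ around its median, hence around its mean.

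Integrating over the midpoint and using \eqref{e.osc} gives $|\E\hat H_{2t}(0,0)-2\E\xi|\leq C\sigma_t$. Integrating over the endpoint gives $|\E\log Z_t-\E\xi|\leq C\sigma_t$. Summing the first bound over the times $2^jt$, we get $|\E\xi-\gamma_\infty t|\leq C\sigma_t$. With \eqref{e.osc}, this proves the proposition for $L=\infty$.

\emph{Step 4: finite $L$.} Let $N$ be the sum of $e^{\hat H_t-\gamma_\infty t}$ over $F$, and let $N_\rho$ be the part coming from paths which leave $\{|x|\leq\rho\ell_t\}$. For $L=\infty$ and $a=c_0/\sigma_t$ with $c_0$ small, Steps 2 and 3 give
\[
\E N^a\leq C,\qquad \E N_\rho^a\leq Ce^{-c\rho^2}.
\]
Kahane's inequality \cite{Ka} says that the mean of a concave function of a normalized Gaussian partition function decreases when the covariance increases pointwise. Since $R\geq0$, periodization increases it, so both bounds hold for every $L$. The first gives (a). The paths which stay in $\{|x|\leq L/4\}$ see a potential whose law does not depend on $L$. This gives (b), and together with the second bound it gives (c).
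\end{proof}

We now fix a sequence $\beta_k\to0$ and lengths $L_k$ which grow fast enough in terms of $\beta_k$. It suffices to prove Theorem~\ref{t.main} along a subsequence of every such sequence. Define
\[
\cL^k_t(x,m;y,m')=\frac{\hat H_{t\tau}\big((Lx,m),(Ly,m')\big)-\gamma_\infty t\tau}{\sigma}-\frac{(x-y)^2}{2t}.
\]
For a kernel $\cL$ write $\cL f(x)=\max_y[\cL(x,y)+f(y)]$. Let $\bar f$ be the mean of $f$ over $\T=\R/\Z$. From now on a \emph{bridge} is a standard Brownian bridge on $\T$ with zero mean. As $t\to0$, we call a quantity \emph{negligible} if it is $O(\exp\{-t^{-c}\})$ for some $c>0$. We set $\eps=t^{3/5}$.

\begin{proposition}\label{p.limit}
Along a subsequence, for every rational $t>0$, $\cL^k_t$ converges in law, locally uniformly, to a continuous kernel $\cL_t(x,y)=\cL_t(x+1,y+1)$ which does not depend on $m,m'$. The variables $\sup\cL^k_t$ and $\inf_{x,y\in[0,1]}\cL_t^k$ have exponential moments of every order which stay bounded as $k\to\infty$. With $\hat\cL_t=\cL_t+(x-y)^2/2t$, the limit has the following properties.
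\begin{itemize}
\item[(P1)] $\cL_{s+t}$ has the law of the composition of independent copies of $\cL_s$ and $\cL_t$. The field $\hat\cL_t$ is stationary on $\R^2$, and its law is invariant under $(x,y)\mapsto(y,x)$.
\item[(P2)] For $t\leq1$, on a square of side $t^{2/3}$, the probabilities of $\sup\hat\cL_t>yt^{1/3}$ and $\inf\hat\cL_t<-yt^{1/3}$ are at most $Ce^{-cy}$ and $Ce^{-c\min(y,t^{-4/3})}$. Each exponential moment of $\sup\cL_t$ and $\inf_{[0,1]^2}\hat\cL_t$ is bounded uniformly in $t\leq1$.
\item[(P3)] If arcs $A_i\subset\T$ are at mutual distances at least $6\eps$, the restrictions of $\cL_t$ to the sets $\{x\in A_i,\ |x-y|\leq\eps\}$ are independent, up to a negligible error in total variation.
\item[(P4)] If $B$ is an independent bridge, then $\cL_tB-\overline{\cL_tB}$ is a bridge.
\item[(P5)] $\E\,\overline{\cL_tB}=-t/2$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Moments.} Proposition~\ref{p.kernel}(a), summed over squares, gives $\Pb[\sup\cL^k_t>y]\leq Ct^{-C}e^{-cyt^{-1/3}}$ for $t\leq1$. This bounds any given positive exponential moment for small $t$, and submultiplicativity extends the bound to all $t$.

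For the lower tail, let $t\leq1\leq y$, and cut the time into $j=\lceil y\rceil$ pieces of length $s=t/j$. Restrict the path to be within $s^{2/3}$ of the straight line at the cutting times. Without noise this has probability at least $C^{-j}$. So $\hat\cL^k_t$ is at least a sum of $j$ independent infima over squares, minus $Cj/\sigma$, and $s^{-C}$ such sums cover all endpoints in $[0,1]^2$. By Proposition~\ref{p.kernel}(b),
\[
\Pb\Big[\inf_{[0,1]^2}\hat\cL^k_t<-y\Big]\leq Cs^{-C}\big(C^je^{-cys^{-1/3}}+e^{-cs^{-4/3}}\big)\leq Ce^{-cy^{4/3}},
\]
as long as $s\tau\geq t_0$. For larger $y$, the bound $\E e^{-\hat H_{t\tau}}\leq e^{Ct\tau}$ on a net gives a tail $Ce^{-c\sigma y}$. Times $t>1$ follow by concatenation.

\emph{Tightness.} Split off a last time interval of small length $s$. By the bounds above, with high probability only displacements smaller than $s^{0.45}$ during that interval contribute. For these, moving $y$ by $s^{2/3}$ and $m'$ arbitrarily changes $\cL^k_s$ by $O(s^{0.1})$, with high probability, by Proposition~\ref{p.kernel}. The same holds at the other end. This gives tightness and independence of $m,m'$. Now (P1) follows from the semigroup property by Laplace's method, from shear invariance and from time reversal. Property (P2) follows from the bounds above.

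\emph{Locality and invariance.} Fix finitely many pairs with $|x-y|\leq\eps$. By Proposition~\ref{p.kernel}(c), outside an event of probability $Ct^{-C}\exp\{-c\eps^2t^{-4/3}\}$, restricting to paths within $\eps$ of the chord changes each value of $\cL^k_t$ by at most $1/\sigma$. The restricted values for different arcs are independent. The bound does not depend on the finite set, so (P3) follows. Property (P4) follows from Proposition~\ref{p.incr}(b) with $\lambda_i$ of order $1/\sigma$, since $\sqrt\tau=o(L)$.

\emph{The mean.} By (P1) and (P4), $\E\overline{\cL_tB}=\mathfrak vt$, with $|\mathfrak v|\leq C$. For $f$ with periodic increments and $\zeta\in\R$, the stationarity of $\hat\cL_t$ gives
\begin{equation}\label{e.shear}
\cL_t(f+\zeta\,\mathrm{id})(x)\law\cL_tf(x+\zeta t)+\zeta x+\zeta^2t/2,\qquad\text{jointly in }x .
\end{equation}
Let $B^\circ=B+\Theta\,\mathrm{id}$, with $\Theta$ an independent standard Gaussian. The increments of $B^\circ$ are a white noise on $\T$. By (P4) and \eqref{e.shear}, so are those of $\cL_tB^\circ$, and
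\begin{equation}\label{e.meanfree}
\E[\cL_tB^\circ(0)-B^\circ(0)]=(\mathfrak v+\tfrac12)t .
\end{equation}
As $t\to0$, the left side is determined, up to a negligible error, by the paths which stay within $2\eps$ of the origin. The potential they see has a law which does not depend on $L$. Repeating the construction with $jL_k$ in place of $L_k$, and converting units, we get $\mathfrak v+\frac12=(\mathfrak v_j+\frac12)/j$ with $|\mathfrak v_j|\leq C$. Letting $j\to\infty$ proves (P5).
\end{proof}

\section{Short time behavior of the limit}\label{s.short}

In this section we use only (P1)--(P5). Let $t$ be small, let $\delta=4\eps$, and let $B$ be a bridge independent of $\cL_t$. We compare the \emph{direct} and the \emph{dual} pair of profiles,
\[
(u,v)=(\cL_tB,\,B)\qquad\text{and}\qquad(u,v)=(B,\,-\cL_t(-B)).
\]

A \emph{staircase} is a nonempty family of closed arcs of $\T$, possibly points, separated by gaps of length at least $10\delta$. Each arc is labeled top or bottom. The \emph{trace} of $(u,v)$ equals $u$ on the top arcs and $v$ on the bottom arcs, modulo one additive constant. A gap has index $a=1$ if it leads from a bottom arc to a top arc, $a=-1$ in the opposite case, and $a=0$ otherwise.

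Let $\Pi$ be the signed product measure under which the increments on the arcs are Brownian, and the jump across a gap of length $\ell$ and index $a$ has Fourier transform
\begin{equation}\label{e.nu}
\exp\{-\ell\theta^2/2-iat\theta^3/6\}.
\end{equation}
The indices sum to zero, so the total increment around $\T$ is a standard Gaussian. Let $\Pi_0$ be $\Pi$ conditioned on this increment being zero.

\begin{lemma}\label{l.stair}
For both pairs, and uniformly over staircases, the law of the trace differs from $\Pi_0$ by a negligible amount in total variation.
\end{lemma}

Both measures have moments bounded by powers of $1/t$. The lemma therefore applies also to test functions of polynomial growth.

\begin{proof}
We start with $B^\circ$ in place of $B$, and $u=\cL_tB^\circ$. We write $\approx$ for equality up to a negligible error. By (P2), outside a negligible event, the maximum defining $u(x)$ is attained within $\eps$ of $x$, for every $x$. So $u(x)-B^\circ(x)$ is a local function of $\cL_t$ and of the increments of $B^\circ$, and (P3) applies to it. Put
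\[
J^+(x)=u(x)-B^\circ(x-\delta),\qquad J^-(x)=B^\circ(x+\delta)-u(x),
\]
and let $\phi_\pm$ be their characteristic functions. They have mean zero by \eqref{e.meanfree}.

Let $[x_1,x_2]$ be a top arc, and let $\mathcal U$ be the increments of $u$ on it. By locality, $J^-(x_1-2\delta)$, $J^+(x_2+2\delta)$ and the triple $(J^+(x_1),\mathcal U,J^-(x_2))$ are independent up to a negligible error. On the other hand,
\[
J^-(x_1-2\delta)+J^+(x_1)=u(x_1)-u(x_1-2\delta),
\]
the same holds at $x_2$, and the increments of $u$ are a white noise. Hence, for $|F|\leq1$,
\[
\phi_-(\theta_1)\phi_+(\theta_2)\,\E\big[e^{i\theta_1J^+(x_1)}F(\mathcal U)e^{i\theta_2J^-(x_2)}\big]\approx e^{-\delta(\theta_1^2+\theta_2^2)}\,\E F(\mathcal U).
\]
In particular $\phi_+\phi_-\approx e^{-\delta\theta^2}$. Restrict the frequencies to $\delta\theta^2\leq t^{-c_1}$, with $c_1$ small. Then dividing by $\phi_\pm$ keeps the errors negligible, and
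\begin{equation}\label{e.factor}
\E\big[e^{i\theta_1J^+(x_1)}F(\mathcal U)e^{i\theta_2J^-(x_2)}\big]\approx\phi_+(\theta_1)\,\phi_-(\theta_2)\,\E F(\mathcal U).
\end{equation}

To find $\phi_+$, add a small slope $\zeta>0$ to $B^\circ$. Computing the result once by the Cameron--Martin formula, and once by \eqref{e.shear} and \eqref{e.factor}, we get
\[
\E\big[e^{i\theta J^+}e^{\zeta\Theta-\zeta^2/2}\big]\approx\phi_+(\theta)\exp\{i\theta(\zeta\delta+\zeta^2t/2)-\theta^2\zeta t/2\}.
\]
Take $\zeta$ equal to the square root of the error bound. This gives $\E[\Theta e^{i\theta J^+}]\approx(i\theta\delta-t\theta^2/2)\phi_+$. Now $\Theta$ is the sum of $J^+(x)$, $J^-(x)$ and the increment of $B^\circ$ over the rest of the circle. The last term contributes a negligible amount by locality. So does $J^-(x)$, as we see from \eqref{e.factor} with $x_1=x_2$ and the same choice of a small $\theta_2$. Thus $\phi_+'\approx-(\theta\delta+it\theta^2/2)\phi_+$, and
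\[
\phi_\pm(\theta)\approx\exp\{-\delta\theta^2/2\mp it\theta^3/6\}.
\]

Add to $J^+(x_1)$ and $J^-(x_2)$ the increments of $B^\circ$ over the next intervals of length $\delta$. This makes the frequencies we excluded negligible. The resulting law and its counterpart from \eqref{e.nu} put negligible mass on jumps larger than one, so Fourier inversion turns \eqref{e.factor} into a bound in total variation. By locality, different top arcs and the remaining increments of $B^\circ$ are independent up to a negligible error. Hence the increments of the trace have law $\approx\Pi$.

To pass to the bridge, reserve an unused interval of length $\delta$ in one gap. Outside it, the increments of $B$ have density $\delta^{-1/2}e^{-\Sigma^2/2\delta}$ with respect to those of $B^\circ$, where $\Sigma$ is their sum. This is also the sum of all the increments and jumps considered above. The density is at most $\delta^{-1/2}$, so the claim follows for the direct pair.

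The trace of the dual pair is minus the trace of the direct pair built from $-B$, with the labels exchanged. Each of these two operations changes the sign of the cubic term in \eqref{e.nu}, so we get $\Pi_0$ again.
\end{proof}

Let $g,g'$ be two more independent bridges, and let $\E'$ be the conditional expectation given them. Define
\[
Y=\max(u+g)+\max(g'-v)
\]
for the direct pair. Let $Y^*$ be the same quantity for the dual pair, and $Y_0$ the same quantity for $u=v=B$. Let $x_+$ and $x_-$ be the maximizers of $B+g$ and $g'-B$. Put $\|f\|=\|f\|_{C^2}+\|f''\|_{L^1}$.

\begin{proposition}\label{p.step}
There is $c>0$ such that, for small $t$,
\begin{equation}\label{e.step1}
\E\big|\E'f(Y)-\E'f(Y^*)\big|\leq C\|f\|t^{1+c},
\end{equation}
and, for the direct pair,
\begin{equation}\label{e.step2}
\E\Big|\E'\big[(\bar u-\bar v)f(Y)\big]-\frac t2\E'\big[f'(Y_0)\big(B(x_+)-B(x_-)\big)-f(Y_0)\big]\Big|\leq C\|f\|t^{1+c}.
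\end{equation}
\end{proposition}

\begin{proof}
Assume $\|f\|=1$. Let $l=\log^2(1/t)$, $w=t^{2/7}$, $M=\max(g+g')$ and $\varrho=M-g-g'\geq0$. Outside an event whose probability is smaller than any power of $t$, the following hold:
\begin{itemize}
\item $|h(x)-h(x')|\leq l(|x-x'|+t)^{1/2}$ for $h=u,v,g,g'$ and all $x,x'$;
\item $\|u-v\|_\infty\leq l^2t^{1/3}$;
\item the set $\{\varrho\leq a\}$ has measure at most $la^2$ for every $a\geq w$.
\end{itemize}
The first two follow from (P2) and (P4). For the third, a Brownian motion spends a time $ya^2$ in a given strip of width $2a$, without going above it, with probability at most $Ce^{-cy}$. One takes a union bound over strips and dyadic $a$, on each half of $\T$. We work on this good event. Its complement is harmless, by the moment bounds in (P2).

With $y_0=M+w$, Taylor's formula reads
\begin{equation}\label{e.taylor}
f(Y)=f(y_0)+f'(y_0)(Y-y_0)+\int_{y_0}^\infty f''(y)(Y-y)_+dy+O\big((y_0-Y)_+^2\big).
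\end{equation}

\emph{Step 1: the remainder.} We have $Y_0\geq M$ and $|Y-Y_0|\leq w$, so the remainder is at most $Cw^2\1\{Y_0\leq M+Cw\}$. On this event, both $B+g$ and $g'-B$ are within $Cw$ of their maxima at the maximizer of $g+g'$. They are then within $Clw$ of their maxima at one point of a grid of mesh $w^2$. Seen from a fixed point, the two processes are pinned Brownian bridges with non-positive cross-covariances. By Slepian's inequality, the probability that both stay below $Clw$ is at most the product of the two probabilities, which is $O(l^4w^4)$. So the remainder has mean $O(l^4w^4)=O(l^4t^{8/7})$. The same holds for $Y^*$.

\emph{Step 2: the integral.} Fix $y\geq y_0$. For $a\in\R$ let
\[
\mathcal T=\{x:u+a\geq y-g\},\qquad\mathcal B=\{x:v+a\leq g'\}.
\]
Then $(Y-y)_+=\int\1\{\mathcal T\neq\emptyset,\,\mathcal B\neq\emptyset\}\,da$. If $x$ belongs to one of these sets and $x'$ to the other, then $w+\varrho(x)\leq2l(|x-x'|+t)^{1/2}+l^2t^{1/3}$, so that
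\begin{equation}\label{e.sep}
|x-x'|\geq\frac{(w+\varrho(x))^2}{25l^2}\gg\delta .
\end{equation}
Call an increasing sequence in $[0,1]$ alternating if it visits $\mathcal T$ and $\mathcal B$ in turn. By \eqref{e.sep}, each of its steps contributes at least $cl^{-2}$ to the integral $\int(w+\varrho)^{-2}$, which is at most $Cl^2$. So its length is at most $k_0=Cl^4$. Let $E_k^{\mathcal T}$ and $E_k^{\mathcal B}$ be the events that there is an alternating sequence of length $k$ starting in the indicated set. Below the maximal length both occur, and at the maximal length exactly one does. Therefore
\begin{equation}\label{e.alt}
\1\{\mathcal T\neq\emptyset,\,\mathcal B\neq\emptyset\}=\sum_{k=2}^{k_0}(-1)^k\big(\1_{E_k^{\mathcal T}}+\1_{E_k^{\mathcal B}}\big).
\end{equation}

Divide $[0,1]$ into $N$ equal cells of length between $10\delta$ and $20\delta$. Split $E_k^{\mathcal T}$ according to the first cell $j_1$ which meets $\mathcal T$, the first cell $j_2\geq j_1+2$ which meets $\mathcal B$, and so on. For given $j_1,\dots,j_k$, the event involves $u$ on the cells $1,\dots,j_1$, then $v$ on the cells $j_1+2,\dots,j_2$, and so on. These arcs form a staircase if $j_k<N$. If $j_k=N$ and $k$ is odd, we join the last arc to the first. If $j_k=N$ and $k$ is even, the first cell cannot meet $\mathcal T$, by \eqref{e.sep}, and we drop it. We treat $E_k^{\mathcal B}$ in the same way.

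After integration in $a$, we have written $(Y-y)_+$ as a signed sum of at most $2k_0N^{k_0}$ functions of traces. They have linear growth, and they are the same for both pairs. Off the good event their sum is still $O(k_0)(Y-y)_+$. Since $N^{k_0}\leq e^{Cl^5}$, Lemma~\ref{l.stair} shows that $\E'(Y-y)_+-\E'(Y^*-y)_+$ is smaller than any power of $t$, uniformly in $y\geq y_0$. Finally, $\E'Y=\E'Y^*=\E'Y_0-t/2$ by (P4) and (P5). This proves \eqref{e.step1}.

\emph{Step 3: proof of \eqref{e.step2}.} Fix $x$, and set $A_x=(x-50\delta,x+50\delta)$,
\[
h_x=\frac{(B(x+21\delta)-B(x+20\delta))^2-\delta}{\delta^2},\qquad\Xi_x=u(x)-v(x)-\frac t2h_x .
\]
We claim that $\E[\Xi_xF]$ is negligible whenever $F$ is a function of linear growth of the trace on a staircase which avoids $A_x$. Let $\Delta$ be the jump across the gap containing $x$, and let $\hat\nu$ be its Fourier transform under $\Pi$. Add the point $x$ to the staircase, with either label. If the part $\Delta_1$ of $\Delta$ to the left of $x$ has length $\ell_1$ and index $a_1$, then
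\[
\int\Delta_1e^{i\theta\Delta}d\Pi=(i\theta\ell_1-a_1t\theta^2/2)\,\hat\nu(\theta).
\]
The two labels give indices which differ by one. So the factor $u(x)-v(x)$ multiplies $\hat\nu$ by $-t\theta^2/2$. Adding instead the bottom arc $[x+20\delta,x+21\delta]$, we find that the factor $h_x$ multiplies $\hat\nu$ by $-\theta^2$. The two contributions to $\Xi_x$ cancel for every value of $\Delta$, hence also under $\Pi_0$. The claim now follows from Lemma~\ref{l.stair}.

Let $Y^x$ be $Y$ with both maxima taken outside $A_x$, and apply \eqref{e.taylor} to it. Step 2, applied to the arc $\T\setminus A_x$, writes $(Y^x-y)_+$ in terms of traces. The variable $Y^x$ itself is a sum of three functions of traces: subtract $u(x-50\delta)$ from the first maximum and add $v(x+50\delta)$ to the second. With the claim and Step 1, we see that $\E'[\Xi_xf(Y^x)]$ is $O(t^{1+c})$ in $L^1$.

Next, $|Y-Y^x|\leq Cl\sqrt\delta$, and $Y=Y^x$ except for a set of $x$ of measure $O(\delta)$. Since $|\Xi_x|\leq Cl^2t^{1/3}$, replacing $Y^x$ by $Y$ costs $O(l^3t^{1/3}\delta^{3/2})=O(t^{1.2})$ after integration in $x$. Thus, with $\bar h=\int h_xdx$,
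\[
\E'\big[(\bar u-\bar v)f(Y)\big]=\frac t2\E'[\bar hf(Y)]+O(t^{1+c})\quad\text{in }L^1 .
\]
We have $\|\bar h\|_{L^2}\leq C\delta^{-1/2}$ and $t^{1/3}\delta^{-1/2}\leq t^{1/30}$, so we may replace $Y$ by $Y_0$ on the right. An increment of $B$ over a length $\delta$ has variance $\delta-\delta^2$. One Gaussian integration by parts therefore gives
\[
\E'[\bar hf(Y_0)]=\E'\big[f'(Y_0)\big(B_\delta(x_+)-B_\delta(x_-)\big)-f(Y_0)\big],
\]
where $B_\delta$ is the convolution of $B$ with the density $\delta^{-2}(\delta-|x|)_+$. Since $\|B_\delta-B\|_\infty\leq Cl\sqrt\delta$, this proves \eqref{e.step2}.
\end{proof}

\begin{corollary}\label{c.swap}
For every rational $T>0$, conditionally on $g$ and $g'$,
\[
\max(B+\cL_Tg)+\max(g'-B)\law\max(B+g)+\max(\cL_Tg'-B).
\]
\end{corollary}

\begin{proof}
Let $t=T/N$. Let $g_j$ and $g'_j$ be obtained from $g$ and $g'$ by applying $j$ independent copies of $\cL_t$, and put $Y_{(j)}=\max(B+g_j)+\max(g'_{N-j}-B)$. By (P4), $g_j$ and $g'_{N-j-1}$ are independent bridges up to additive constants, which only translate $f$. Condition on them and on $g,g'$. By the symmetry in (P1), $Y_{(j+1)}$ and $Y_{(j)}$ then have the laws of $Y$ and $Y^*$. Sum \eqref{e.step1} over $j$ and let $N\to\infty$.
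\end{proof}

\section{Proof of Theorem~\ref{t.main}}\label{s.proof}

Fix $n\neq0$. Constants may now depend on $n$. Let $\mu_0$ be the law of the bridge, and define on $L^2(\mu_0)$ the operator
\[
\cQ F(g)=\E\big[e^{n\max(g+B)}F(-B)\big].
\]
It is Hilbert--Schmidt and has a strictly positive kernel. By Jentzsch's theorem \cite[Section V.6]{Sch}, its spectral radius $\Lambda(n)>0$ is a simple and strictly dominant eigenvalue, with a positive eigenfunction $\psi$. The left eigenfunction is $\psi(-g)$. The family $\cQ$ is analytic in $n$, so $\Lambda$ is real analytic on $\R$, and
\begin{equation}\label{e.Lprime}
\frac{\Lambda'(n)}{\Lambda(n)}=\frac{\E[\max(g+B)\,e^{n\max(g+B)}\psi(-g)\psi(-B)]}{\E[e^{n\max(g+B)}\psi(-g)\psi(-B)]}.
\end{equation}
The formula $\psi=\Lambda^{-1}\cQ\psi$ extends $\psi$ continuously to all of $C(\T)$, with
\begin{equation}\label{e.psi}
\psi(g+a)=e^{na}\psi(g),\qquad c\leq\psi(g)e^{-n\max g}\leq C .
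\end{equation}

\begin{lemma}\label{l.eigen}
There is a number $G(n)$ such that $\E\psi(\cL_Tg)=e^{TG(n)}\psi(g)$ for all $g\in C(\T)$ and rational $T>0$. For every $F\geq0$ with $F(g+a)=e^{na}F(g)$,
\begin{equation}\label{e.left}
\E[\psi(-B)F(\cL_TB)]=e^{TG(n)}\,\E[\psi(-B)F(B)].
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi(g)=\E\psi(\cL_Tg)$. Take the exponential moment of order $n$ in Corollary~\ref{c.swap}, multiply by $\psi(-g')$, and average over $g'$. The left side gives $\Lambda^2\varphi(g)$. On the right, the symmetry in (P1) lets us replace $\max(\cL_Tg'-B)$ by $\max(g'+\cL_T(-B))$, and we get $\Lambda\cQ\varphi(g)$. So $\varphi$ is a multiple of $\psi$, first $\mu_0$-almost everywhere, and then everywhere by continuity. By (P1) the factor is exponential in $T$.

The same symmetry now gives \eqref{e.left} for $F(h)=e^{n\max(g+h)}$, with any $g\in C(\T)$. These functions determine a measure $\mu$ on the functions with zero mean. Indeed, let $\hat\mu$ be the image of $e^{-na}da\otimes\mu(dh)$ under $(a,h)\mapsto a+h$. Then $|n|^{-1}\int Fd\mu$ is the $\hat\mu$-measure of the set $\{f\leq-g\}$ if $n<0$, and of its complement if $n>0$. These sets are stable under intersection and generate the Borel $\sigma$-field. Hence they determine $\hat\mu$; for $n>0$ one first restricts to $\{\max f>-j\}$, which has finite measure. This proves \eqref{e.left}.
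\end{proof}

By \eqref{e.psi}, $G(n)=\lim_{T\to\infty}T^{-1}\log\E e^{n\sup\cL_T}$. So $G$ is convex on $\R$, with $G(0)=0$.

\begin{lemma}\label{l.G}
For all $n$,
\begin{equation}\label{e.Gprime}
G'(n)=-\frac12+\frac n2\,\frac{\Lambda'(n)}{\Lambda(n)} .
\end{equation}
Consequently $G$ is real analytic, and it satisfies \eqref{e.DL}.
\end{lemma}

\begin{proof}
Let $n\neq0$. Starting from a bridge $g_0$, apply $N$ independent copies of $\cL_t$ to get $g_1,\dots,g_N$. Weight this sequence by $\psi(-g_0)\psi(g_N)$ and normalize. By Lemma~\ref{l.eigen}, the profiles $g_j-\bar g_j$ are then stationary, and each increment $\bar g_{j+1}-\bar g_j$ has mean
\[
b_t=\frac{\E[(\bar u-\bar v)\psi(u)\psi(-v)]}{\E[\psi(u)\psi(-v)]},
\]
where $(u,v)$ is the direct pair. Apply Jensen's inequality to $e^{(n'-n)\max g_N}$, use \eqref{e.psi}, and let $N\to\infty$. This gives $G(n')-G(n)\geq(n'-n)b_t/t$, so $b_t/t$ is a subgradient of $G$ at $n$.

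The product $\Lambda^2\psi(u)\psi(-v)$ is the average of $e^{nY}\psi(-g)\psi(-g')$ over $g,g'$. We apply \eqref{e.step2} to $f(y)=e^{ny}$, after cutting off $|Y|$, $\|g\|_\infty$ and $\|g'\|_\infty$ at $\log^{2/3}(1/t)$. The cutoff changes the expectations by less than any power of $t$, and it makes $\|f\|$ and the weights $t^{-o(1)}$. Hence
\[
\lim_{t\to0}\frac{b_t}t=-\frac12+\frac n2\,\frac{\E[(B(x_+)-B(x_-))\,e^{nY_0}\psi(-g)\psi(-g')]}{\E[e^{nY_0}\psi(-g)\psi(-g')]} .
\]
After averaging over $g'$, the weight is proportional to $e^{n\max(g+B)}\psi(-g)\psi(-B)$, which is symmetric in $g$ and $B$. So the mean of $B(x_+)$ is half that of $\max(g+B)$, namely $\Lambda'/2\Lambda$ by \eqref{e.Lprime}. The same is true of $-B(x_-)$. The right side of \eqref{e.Gprime} is thus a subgradient of $G$ for all $n\neq0$. It is continuous, so \eqref{e.Gprime} follows.

We now compute $\Lambda(-p)$ for $p>0$. Let $B_0,\dots,B_K$ be independent Brownian bridges pinned to zero at the origin. Recentering them changes $\sum_{i=1}^K\max(B_{i-1}-B_i)$ only by two boundary terms. So $\Lambda(-p)$ is the limit of the $K$-th root of
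\[
\E\exp\Big\{-p\sum_{i=1}^K\max(B_{i-1}-B_i)\Big\}=p^K\int_{0=x_0<\dots<x_K}e^{-px_K}\,\Pb[x_0+B_0<\dots<x_K+B_K]\,dx .
\]
By the Karlin--McGregor formula \cite{KMG}, the probability equals $(2\pi)^{(K+1)/2}\det[\mathsf p(x_i-x_j)]$, where $\mathsf p$ is the standard Gaussian density. For $z>0$, the Fredholm expansion gives
\[
\sum_{K\geq0}z^{K+1}\int_{0=x_0<\dots<x_K}e^{-px_K}\det[\mathsf p(x_i-x_j)]\,dx=p^2\int_0^\infty e^{-p\ell}\big(\det(1+z\mathsf p)_{L^2(0,\ell)}-1\big)d\ell .
\]
The series has radius of convergence $p\sqrt{2\pi}/\Lambda(-p)$. By Szeg\H o's limit theorem for truncated convolution operators \cite{GS},
\[
\lim_{\ell\to\infty}\frac1\ell\log\det(1+z\mathsf p)_{L^2(0,\ell)}=\frac1{2\pi}\int_\R\log\big(1+ze^{-q^2/2}\big)dq=-\frac{\Li_{3/2}(-z)}{\sqrt{2\pi}} .
\]
The radius is the value of $z$ at which this limit equals $p$. With $\zeta=-z$, we conclude that
\[
n=\frac{\Li_{3/2}(\zeta)}{\sqrt{2\pi}},\qquad\Lambda(n)=\frac{\sqrt{2\pi}\,n}{\zeta}.
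\]
Then \eqref{e.Gprime} becomes $\zeta\,dG/d\zeta=-n/2$. This gives \eqref{e.DL} for $\zeta<0$, and for all $\zeta<1$ by analyticity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\overline M_T=\sup\cL_T$ and $\underline M_T=\min_{x,y}\max_{j\in\Z}\cL_T(x,y+j)$. We know that $\E e^{n\overline M_T}$ is within constant factors of $e^{TG(n)}$. Composing three independent kernels of lengths $1,T,1$ gives
\[
\underline M_1+\overline M_T+\underline M_1'\leq\underline M_{T+2}\leq\overline M_{T+2},
\]
with independent terms on the left. So $\E e^{n\underline M_T}$ is also within constant factors of $e^{TG(n)}$, for $T>2$.

Let $\overline Z$ and $\underline Z$ be the supremum and the infimum of the Green function of \eqref{e.she} at time $T\tau$, multiplied by the volume of the torus. Then $Z_{jT\tau}$ lies between products of $j$ independent copies of $\underline Z$ and of $\overline Z$. Hence $T\tau\lambda_L(n/\sigma)$ lies between $\log\E\underline Z^{n/\sigma}$ and $\log\E\overline Z^{n/\sigma}$. By Proposition~\ref{p.limit}, the variables $(\log\overline Z-\gamma_\infty T\tau)/\sigma$ and $(\log\underline Z-\gamma_\infty T\tau)/\sigma$ converge to $\overline M_T$ and $\underline M_T$, together with their exponential moments. Thus the functions
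\[
G_k(n)=\tau\big[\lambda_L(n/\sigma)-\gamma_\infty n/\sigma\big]
\]
satisfy $\limsup_k|G_k(n)-G(n)|\leq C/T$. Letting $T\to\infty$ proves \eqref{e.main}.

By Jensen's inequality, $G_k(n)\geq n\tau(\gamma_L-\gamma_\infty)/\sigma$ for both signs of $n$. Since $\tau/\sigma=L/\chi$ and $G'(0)=-\frac12$, this gives \eqref{e.KM}.
\end{proof}

\section{Further questions}\label{s.remarks}

Theorem~\ref{t.main} stops short of the full conjecture of \cite{DA}. At fixed $\beta$ one expects exact convergence as $L\to\infty$, with $\chi$ replaced by a renormalized constant. We have shown only that every limit point is close to $G$ when $\beta$ is small. The limit $\beta\to0$ was needed just for (P4), where it removes the relative error $\beta^{2/5}$ of Lemma~\ref{l.ibp}(b). To remove it at fixed $\beta$, one would have to show that the interaction of two polymers at the time they merge is asymptotically independent of the large scale profile.

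The convergence in \eqref{e.main} is for real $n$. It does not by itself give the convergence of the individual cumulants of order two and higher. Finally, our constants depend on $W$, so the theorem says nothing about the torus $\T_L^d$ with $d\geq2$, where different exponents are expected.

\end{document}
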